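\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2cm]{geometry}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\RR}{\mathcal{R}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{problem}{Problem}

\begin{document}
\title{Triply periodic surfaces and the exceptional set of their chaotic directions: a proof of the Novikov--Maltsev conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\textbf{Abstract.}
Cut a smooth triply periodic surface by a family of parallel planes. The direction of the planes is called chaotic if one of the resulting curves does not stay in a strip. We prove that for every such surface the chaotic directions form a set of Hausdorff dimension strictly less than two, as conjectured by Novikov and Maltsev. No genericity or symmetry is assumed, and the gap depends only on the genus. The proof replaces the Rauzy induction by a partition of the space of directions that follows the large-scale shape of the curves.
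\end{center}

\section{Introduction.}
\subsection{How many plane sections are chaotic? Background and main result.}

Take a closed orientable $C^\infty$ surface $M$ embedded in $\T^3=\R^3/\Z^3$, and let $\widehat M\subset\R^3$ be its preimage. For a non-zero covector $H$, the planes $\{H=\mathrm{const}\}$ cut $\widehat M$ along curves, which we call \emph{leaves}. Novikov \cite{N82} asked how they behave at infinity. They are the semiclassical trajectories of an electron on the Fermi surface of a metal in the magnetic field $H$.

By the work of Zorich \cite{Z84} and Dynnikov \cite{D97,D99}, a leaf is usually closed or follows a straight line at bounded distance. We call the direction $[H]\in\R\mathbf P^2$ \emph{chaotic} if some regular leaf is not contained in a strip.\footnote{When the coordinates of $H$ are rationally independent, this is equivalent to the existence of a minimal component of genus greater than one, see \cite{D97,D99}. The other directions form a set of dimension one, so the choice of definition does not affect Theorem \ref{thm:main}.} Such directions exist, see \cite{DL17,DMN22} for surveys. Dynnikov showed that chaotic pairs $(M,H)$ lie in a set of codimension one. This gives no bound for a given surface, since a symmetry can force the codimension one condition for all $H$ at once. The basic example is
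\begin{equation}\label{eq:cos}
\cos 2\pi x_1+\cos 2\pi x_2+\cos 2\pi x_3=0,
\end{equation}
for which Novikov \cite{N00} predicted a set of chaotic directions of dimension between $1$ and $2$. The conjecture of Novikov and Maltsev \cite{MN04}, as formulated in \cite{P21} (see also \cite{AHS16}), says that this dimension is less than $2$ for every fixed surface.

The conjecture was known for the skew polyhedron $\{4,6\,|\,4\}$. Its chaotic directions are described by the Rauzy gasket \cite{DD09}, which has dimension less than two by a theorem of Avila, Hubert and Skripchenko \cite{AHS16-1}. Hubert and Paris-Romaskevich \cite{HP18} found the same gasket behind the non-linearly escaping trajectories of triangle tiling billiards, and suggested a link with Novikov's problem. This link is established in \cite{P21}. That paper also announces a result of Dynnikov, Hubert, Mercat, Paris-Romaskevich and Skripchenko: chaotic regimes have measure zero in the centrally symmetric case of genus three. These works rely on explicit renormalization algorithms, each adapted to one family.

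We prove the conjecture in general.

\begin{theorem}\label{thm:main}
For every $g$ there exists $\varepsilon(g)>0$ with the following property. If $M\subset\T^3$ is a closed orientable embedded $C^\infty$ surface whose components have genus at most $g$, then the set of its chaotic directions has Hausdorff dimension at most $2-\varepsilon(g)$.
\end{theorem}

The theorem applies in particular to the surface \eqref{eq:cos}, to every regular Fermi surface and to every embedded triply periodic minimal surface.

To each direction and each time $t$ we attach a convex body, the typical shape of a piece of leaf of length $e^t$. The proof has two steps. In the first, this body often grows in all directions. Since leaves cannot cross, its area is then as small as possible. This produces a nearby rational direction with a stable closed leaf, hence a hole in the chaotic set. In the second step the body grows in one direction only, and the leaves move almost ballistically. This forces two saddles to have almost the same height. We show that few pairs of saddles can play this role, so that such coincidences cannot occur often.

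Several ingredients are classical. Closed leaves create holes here as they do in Nogueira's theorem on exchanges with flips \cite{N89} and in \cite{HP18}. Rational directions, the surgery along closed leaves and the Euler characteristic of sections are the tools of \cite{Z84,D97,D99}. Lemma \ref{lem:drift} adapts the height functions of Eskin, Margulis and Mozes \cite{EMM98}. The passage from ballistic motion to a near saddle connection is a relative of Masur's criterion \cite{M92}.

\subsection{Plan of the paper.}
In Section \ref{sec:model} we reduce Theorem \ref{thm:main} to Proposition \ref{prop:local}, on a family of interval exchange transformations. Section \ref{sec:cells} constructs the partition of the parameter space. The first step is carried out in Section \ref{sec:spread}. Section \ref{sec:ballistic} describes ballistic leaves, and Section \ref{sec:tau} builds the coordinate used to count pairs of saddles. Propositions \ref{prop:spread}, \ref{prop:regular} and \ref{prop:tau} are proved separately in these three Sections and combined in Section \ref{sec:end}. Open questions are collected in Section \ref{sec:open}.

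\section{From plane sections to interval exchange transformations.}\label{sec:model}
\subsection{Removing the closed leaves.}

We refer to the value of $H$ as the \emph{height}. Call $H$ \emph{ordinary} if its coordinates are rationally independent, if $[H]$ is a regular value of the Gauss map, and if no two critical points of $H|_{\widehat M}$ have the same height. The other directions form a set of dimension at most one. For the second condition this is the Sard--Federer theorem \cite[3.4.3]{F69}. For the third, note that near a regular value a critical point $z(H)$ depends smoothly on $H$, and that
\begin{equation}\label{eq:envelope}
\text{the differential of } H\mapsto H(z(H)) \text{ is } z(H).
\end{equation}
Hence each of the countably many coincidences of heights defines a smooth curve.

\begin{definition}[\textbf{\emph{Reduced pairs}}]
A pair $(M,H_0)$ is \emph{reduced} if $M$ is connected, null-homologous and of genus $g\ge2$, the covector $H_0$ is ordinary, all its critical points on $M$ are saddles, and there are no saddle connections. A loop counts as a saddle connection.
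\end{definition}

By Maier's theorem (see \cite{DL17}), the saddle connections of a closed Morse $1$-form cut a surface into regions filled by closed leaves and minimal components. In particular the foliation of a reduced pair is minimal.

\begin{proposition}\label{prop:local}
If $(M,H_0)$ is a reduced pair of genus $g$, then in some neighbourhood of $[H_0]$ the set $E$ of directions without saddle connections has dimension at most $2-\varepsilon(g)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Proposition \ref{prop:local}]
Let $H_0$ be ordinary for $M$. All its saddle connections are loops. Its loops and closed leaves lift to closed plane curves, so they persist for $H$ close to $H_0$.

Let $Y$ be a minimal component. Each of its boundary loops bounds a plane disc. These discs are embedded and disjoint in $\T^3$, and the unbounded leaves of $Y$ cannot enter them. Glue them to $Y$. The surface leaves such a disc downwards at the saddle and upwards along the rest of the loop, or the other way round. So tilting the disc slightly and smoothing leaves no critical point near it. We get an embedded surface $M_Y$ of genus at most $g$, on which the critical points are the saddles of $Y$ without loops.

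For $H$ close to $H_0$, a leaf leaves a modified region at the height at which it entered, on $M$ as on $M_Y$. Hence every unbounded leaf on $\widehat M$ stays at bounded distance from a leaf on some $\widehat{M_Y}$. If the image of $H_1(M_Y)$ in $\Z^3$ has rank at most two, the leaves of an ordinary $H$ on $\widehat{M_Y}$ lie in strips. Otherwise $M_Y$ has genus at least two. It is also null-homologous, because it has zero intersection with its own loops. So $(M_Y,H_0)$ is reduced.

If $H$ is ordinary, close to $H_0$, and has the same number of loops on $M$, then it has no saddle connection on $M_Y$. Thus the set of ordinary chaotic directions with a given number of loops has dimension at most $2-\min_{g'\le g}\varepsilon(g')$ near each of its points. A countable subcover concludes the proof.
\end{proof}

\subsection{A family of interval exchange transformations: definitions and notations.}\label{subs:model}

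Fix a reduced pair $(M,H_0)$. Choose a vector $\ee$ with rationally independent coordinates and $H_0(\ee)=1$. Denote by $x\mapsto\bar x$ the projection along $\ee$ onto $\ker H_0=\R^2$. We use a Euclidean norm $|\cdot|$ in which $\ee$ is a unit normal to this plane. A covector $\eta$ of $\R^2$ acts on $\R^3$ by $\eta(x)=\eta(\bar x)$. Directions are parametrized by $H=H_0+h$, where $h$ runs over a small disc $U$ of such covectors.

Choose an arc $\sigma\subset M$ transversal to the foliation, with generic endpoints, and a lift of it. The saddles and the two endpoints are the \emph{marked points} $z_1(h),\dots,z_{2g}(h)$, for which we also fix lifts. If $U$ is small, every leaf meets $\sigma$. Parametrize $\sigma$ by its interval of heights $I$. The first return map is an interval exchange transformation
$$T_h(y)=y-H(n(y)),\qquad n(y)\in\Z^3,$$
where the leaf issued from $y$ arrives at $\sigma+n(y)$. Its combinatorics and the values of $n$ do not depend on $h\in U$. The endpoints of the exchanged intervals are heights of lifts of marked points. For $h\in E$ the map $T_h$ is minimal. For a covector $\zeta$ of $\R^3$ we have $\int_I\zeta(n(y))\,dy=\pm\int_Md\zeta\wedge dH$, and $M$ is null-homologous. Therefore
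\begin{equation}\label{eq:drift}
\int_I n(y)\,dy=0 .
\end{equation}

A \emph{segment} is a finite piece of orbit $y_0,\dots,y_{l-1}$. Its \emph{itinerary} is the list of exchanged intervals it visits, and its \emph{vector} is $\sum n(y_i)$. A \emph{tower} of width $\lambda$ is a family of segments with a common itinerary, issued from an interval $B$ of length $\lambda$, such that the floors $B,\dots,T^{l-1}B$ are disjoint. The first return map to a union of boundedly many intervals splits into boundedly many towers, its \emph{branches}. We denote by $J(\Delta)$ the $\Delta$-neighbourhood of the endpoints of the exchanged intervals and of their images.

Let $\RR$ be the set of non-zero expressions $r=z_j-z_i+n$ with $n\in\Z^3$. They are smooth functions of $h$, and they include the non-zero integer vectors.

\smallskip
\emph{Conventions.} The letters $C,c$ denote positive constants that depend only on $g$, unless other arguments are shown. Constants $C_M$ may depend on everything fixed in this paragraph. Times $t$ are integers larger than some $t_*$, and $\delta_t=e^{-t}$. The symbol $o(1)$ refers to $t\to\infty$. Both $t_*$ and the rate of $o(1)$ may depend on $M$. A set is \emph{negligible} if its dimension is at most $2-\varepsilon$, with $\varepsilon>0$ depending only on $g$ and on auxiliary parameters. These will be chosen in terms of $g$, so our goal is to show that $E$ is negligible.

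\section{A partition of the parameter space adapted to the leaves.}\label{sec:cells}
\subsection{Frequency of crossings.}

\begin{definition}[\textbf{\emph{Crossings}}]
An \emph{$\eta$-crossing} is a segment whose vector $x$ satisfies $|\eta(x)|\ge1$. A function $\psi\ge0$ on $I$ \emph{hits} the $\eta$-crossings if $\sum\psi(y_i)\ge1$ along almost every one of them. Their \emph{frequency} $N(\eta)=N_h(\eta)$ is the infimum of $\int\psi$ over such functions.
\end{definition}

The function $N$ is even and non-decreasing along rays, and $N(\eta)\le C_M|\eta|$. Its value at a convex combination of covectors is at most the sum of its values at them. If $|\eta|\le C/t$ and $R\ge1$, cutting an $(\eta/R)$-crossing into $\eta$-crossings gives
\begin{equation}\label{eq:scale}
N(\eta/R)\le\frac{N(\eta)}{\max\{1,(1-o(1))R-1\}}\le\frac{3N(\eta)}R .
\end{equation}
If a tower of width $\lambda$ contains $X$ disjoint $\eta$-crossings, then $\lambda X\le N(\eta)$.

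Let $|\cdot|_t=|\cdot|_{t,h}$ be the norm on covectors of $\R^2$ defined by the convex hull of
$$\{\eta:\ N(\eta)\le\delta_t,\ |\eta|\le1/t\}.$$
We use the same symbol for the dual norm on vectors. By the remarks above,
\begin{equation}\label{eq:norm}
t|\eta|\le|\eta|_t\le C_Me^t|\eta|,\qquad |\eta|_t\le|\eta|_{t+s}\le3e^s|\eta|_t,\qquad N(\eta)\le C\delta_t|\eta|_t\ \text{ if }|\eta|_t<1 .
\end{equation}
The last inequality shows that
\begin{equation}\label{eq:hull}
|\bar x|_t\le Cm\quad\text{for the vector $x$ of any segment in a tower of width at least $\delta_t/m$, $m\ge1$.}
\end{equation}

\begin{lemma}\label{lem:stable}
If $|h'-h|_{t,h}\le C\delta_t$, then the ratio of $|\cdot|_{t,h'}$ and $|\cdot|_{t,h}$ is bounded above and below by constants.
\end{lemma}
\begin{proof}
Write $\xi=h'-h$ and $\delta=\delta_t$. By \eqref{eq:norm} we may decrease $t$ by a constant and assume $|\xi|_{t,h}<\delta$. Then the endpoints of the exchanged intervals move by $o(\delta)$ between $h$ and $h'$. Take $|\eta|_{t,h}<1$. Let $\psi$, with $\int\psi\le C\delta$, hit the $\eta$-crossings and the $(\xi/\delta)$-crossings of $T_h$.

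Consider an $\eta$-crossing of $T_{h'}$ that avoids $J(3\delta)$, and stop it as soon as it is a crossing for $\eta$ or for $\xi/\delta$. For $|s|\le\delta/2$, the $T_h$-orbit of $y_0+s$ follows this segment within $2\delta$ and has the same itinerary. So $\psi$ hits it. Averaging over $s$, we see that
$$\mathbf 1_{J(3\delta)}(y)+\delta^{-1}\int_{|s|\le2\delta}\psi(y+s)\,ds$$
hits the $\eta$-crossings of $T_{h'}$. Hence $N_{h'}(\eta)\le C\delta$ and $|\cdot|_{t,h'}\le C|\cdot|_{t,h}$. In particular $|\xi|_{t,h'}\le C\delta$, and we may exchange $h$ and $h'$.
\end{proof}

\subsection{Cells.}

By Lemma \ref{lem:stable} and \eqref{eq:norm}, the quantity $\inf\{\delta_t:|h'-h|_{t,h}\le\delta_t\}$, truncated at $\delta_{t_*}$ and symmetrized, is a geometrically doubling quasi-metric on $U$. Its triangle inequality holds with a constant $C$. Such a space has nested Borel partitions whose elements lie between two balls of comparable radii, with constants depending only on $C$ (Christ \cite{C90}; we use the form in \cite[Section 2]{HK12}).

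So for every time $t$ we have a partition into \emph{cells}, which refines the previous ones. The cell $Q_t(h)$ containing $h$ lies between two balls for $|\cdot|_{t,h}$, of radii $c\delta_t$ and $C\delta_t$. Shrinking $U$, we disregard the cells near its boundary.

\begin{lemma}\label{lem:dim}
If $A_t$ is a union of cells of time $t$ of total area at most $C_Me^{-\kappa t}$, where $0<\kappa\le1$, then $\limsup A_t$ has dimension at most $2-\kappa/2$.
\end{lemma}
\begin{proof}
By \eqref{eq:norm}, a cell lies in a convex set of comparable area that contains a Euclidean disc of radius $e^{-2t}/C_M$. Hence $A_t$ is covered by $C_Me^{(4-\kappa)t}$ discs of radius $e^{-2t}$.
\end{proof}

On $\R^3$ and on its dual we use the norms
$$\|x\|_t=\max\{|\bar x|_t,\ e^t|H(x)|\},\qquad \|q\|^*_t=|q-q(\ee)H|_t+e^{-t}|q(\ee)| .$$

\begin{lemma}\label{lem:trans}
Let $Q$ be a cell of time $t$, let $r\in\RR$, and let $q\ne0$ be a covector of $\R^3$. Then $\|r\|_t$ and $\|q\|_t^*$ are constant on $Q$ up to a factor $C$. For $u>0$, each of the inequalities
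$$e^t|H(r)|\le u\|r\|_t,\qquad |q-q(\ee)H|_t\le u\|q\|^*_t$$
holds on a part of $Q$ of relative area at most $Cu$.
\end{lemma}
\begin{proof}
Take affine coordinates in which $Q$ is comparable to the unit disc, and freeze the norm $|\cdot|_t$ by Lemma \ref{lem:stable}. The map $h\mapsto q-q(\ee)H$ is a homothety or a constant, and $\|q\|_t^*$ is comparable to the size of its value plus the size of its derivative. This gives the claims for $q$.

By \eqref{eq:envelope}, $\|r\|_t$ is comparable to the size of the value plus the size of the gradient of $h\mapsto e^tH(r)$. The Euclidean diameter of $Q$ is $o(\delta_t)$, so this gradient varies by $o(\delta_t)$. On the other hand $\|r\|_t\ge\delta_t/C_M$, by \eqref{eq:norm} and because the marked points are distinct in $\T^3$. So either the function is comparable to $\|r\|_t$ throughout $Q$, or its derivative in some fixed direction is. Both claims follow.
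\end{proof}

\subsection{Resonances are rare.}

Suppose that to every cell $Q$ and every integer $j\ge j_0$ we have attached a set $\RR(Q,j)\subset\RR$ with at most $e^{j/2}$ elements. Call the interval $[s,s+j]$ \emph{resonant} for $h$ if
$$|H(r)|\le e^{-s-j}|\bar r|_s\quad\text{for some }r\in\RR(Q_s(h),j).$$

\begin{lemma}\label{lem:res}
Let $\theta>0$ and let $j_0$ be large in terms of $\theta$ and $g$. For $h$ outside a negligible set and all large $n$, the resonant intervals contained in $[0,n]$ cover a length at most $\theta n$.
\end{lemma}
\begin{proof}
If $r$ makes $[s,s+j]$ resonant for $h$, then $\|r\|_{s+j}\le\|r\|_s$ at $h$. By Lemma \ref{lem:trans}, the inequality $e^s|H(r)|\le Ce^{-j}\|r\|_s$ holds on all of $Q_{s+j}(h)$. Hence such cells occupy a proportion at most $Ce^{-j/2}\le e^{-j/3}$ of any cell of time $s$.

If the resonant intervals cover more than $\theta n$, some of them with disjoint interiors cover at least $\theta n/2$. For a given family of this kind, the cells of time $n$ where it is resonant have area at most $C_Me^{-\theta n/6}$. The family has at most $n/j_0$ members, so there are at most $e^{\theta n/12}$ families when $j_0$ and $n$ are large. Apply Lemma \ref{lem:dim}.
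\end{proof}

\section{Leaves that spread in all directions.}\label{sec:spread}

Fix a large integer $D$ and cut the time into \emph{windows} $[t,t+D]$, $t\in D\Z$. Let $\gamma_+$ and $\gamma_-$ be the maximum and the minimum of $\log(|\eta|_{t+D}/|\eta|_t)$ over $\eta\neq0$. Let $e^{v_t}$ be the volume of the unit ball of $\|\cdot\|_t$. Then
\begin{equation}\label{eq:volume}
0\le\gamma_-\le\gamma_+\le D+C,\qquad |v_{t+D}-v_t-(\gamma_++\gamma_--D)|\le C .
\end{equation}
The aim of this Section is the following statement.

\begin{proposition}\label{prop:spread}
Let $\theta>0$ and let $D$ be large in terms of $\theta$ and $g$. For $h\in E$ outside a negligible set and all large $n$, the sum of $\gamma_-$ over the first $n$ windows is at most $\theta Dn$.
\end{proposition}

\subsection{Non-degeneracy of the lattice.}

Define the \emph{score} of a non-zero integer vector $x$, of a non-zero integer covector $q$, and of $r=z_j-z_i+n$ with $i\ne j$, to be respectively
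$$-\log\|x\|_t-\frac{v_t}3,\qquad -\log\|q\|_t^*+\frac{v_t}3,\qquad \frac12\Big(-\log\|r\|_t-\frac{v_t}3\Big).$$
Let $V_t$ be the largest score. It measures the degeneracy of the lattice and of the marked points in the norm $e^{v_t/3}\|\cdot\|_t$, whose unit ball has volume one. It is constant on cells of time $t$ up to an additive error $C$.

\begin{lemma}\label{lem:drift}
There is $V_*=V_*(D)$ such that for $h$ outside a negligible set and all large $n$, the sum of $\gamma_-$ over those of the first $n$ windows where $V_t>V_*$ is at most $Cn$. Here $C$ does not depend on $D$.
\end{lemma}
\begin{proof}
During a window each score changes by at most $C_1D$. So $V_{t+D}$ is attained by an object whose score at time $t$ is at least $V_t-2C_1D$. The score of the cross product of two vectors, or of two covectors, is at least the sum of their scores minus $C$. The difference of two elements $r$ with the same $(i,j)$ is an integer vector, and its score is at least twice the smaller of theirs minus $C$. Hence, if $V_t>V_0=C_2D$ with $C_2$ large, there are at most $C$ primitive competitors on the cell $Q_t(h)$.

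We have $\|r\|_{t+D}\ge e^{t+D}|H(r)|$ and $\|q\|^*_{t+D}\ge e^{\gamma_-}|q-q(\ee)H|_t$. By \eqref{eq:volume} we also have $-D-C\le v_{t+D}-v_t\le\gamma_-+C$. Lemma \ref{lem:trans}, applied to each competitor, now gives
$$V_{t+D}\le V_t-\gamma_-/3+X\quad\text{whenever }V_t>V_0,$$
where $X\ge0$ exceeds $u$ on a proportion at most $Ce^{-u}$ of each cell of time $t$. We may take $X$ constant on cells of time $t+D$.

Set $V'=\max\{V,V_0+C_1D\}$ and $V_*=V_0+C_1D+D$. Then $V'$ increases by at most $X$ in every window, and by at most $X-\gamma_-/3$ if $V_t>V_*$. The mean of $e^{X/2}$ on each cell of time $t$ is at most $C$. So for a suitable $C$, the sum of $X$ over $n$ windows exceeds $Cn$ only on an area $C_Me^{-n}$. We conclude by Lemma \ref{lem:dim}.
\end{proof}

\subsection{A bound on the volume.}

The next lemma uses that $M$ is embedded.

\begin{lemma}\label{lem:volume}
There are $\gamma_0=\gamma_0(g)$ and $v_*=v_*(D)$ such that, for large $t$, the inequalities $V_t\le V_*$ and $\gamma_-\ge\gamma_0$ imply $v_t\le v_*$.
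\end{lemma}
\begin{proof}
Measure the plane by a Euclidean norm comparable to $|\cdot|_t$. If $V_t\le V_*$, then $\Z^3$ has a basis of $\|\cdot\|_t$-norm at most $C(D)e^{-v_t/3}$. A single step of a leaf has size at most $C_M/t$. In this proof, $o(1)$ is a quantity that tends to zero with these two numbers, at a rate depending only on $D$ and $g$. We show that they cannot both be very small.

\emph{Step 1: wide arcs.} Take $\Delta=c\delta_{t+D}$ such that $J(\Delta)$ has measure at most $\delta_{t+D}/2$. Take $\psi$ with $\int\psi\le C\delta_t$ that hits the crossings of two coordinate covectors, and $A=Ce^D$ with $\int\psi/A\le\delta_{t+D}/2$. Call an arc of a leaf \emph{admissible} if it belongs to a segment avoiding $J(\Delta)$ and can be cut into at most $A$ parts of diameter at most a suitable constant $C_1$.

If $|\eta|_t=1$, then $\eta'=2e^{-\gamma_-}\eta$ satisfies $|\eta'|_{t+D}>1$ and $|\eta'|\le1/(t+D)$. So $N(\eta')>\delta_{t+D}$, and $\mathbf 1_{J(\Delta)}+\psi/A$ fails to hit some $\eta'$-crossing. Thus in every direction some admissible arc has width at least $ce^{\gamma_0}$.

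\emph{Step 2: of two admissible arcs $\alpha,\beta:[0,1]\to\widehat M$, one lies within $o(1)$ of a translate of the other.} The arc $\alpha$ belongs to a continuous family of leaf arcs $\alpha_s$, $|s|<\Delta$, whose heights differ from that of $\alpha$ by $s$ and whose projections are $o(1)$-close to $\bar\alpha$. Push $\beta$ slightly off $\widehat M$ inside its plane. Then $\alpha_s(a)-\beta(b)$ is never an integer vector.

Take a square grid of mesh $\epsilon=o(1)$, much larger than the two small numbers above. Within $\epsilon/100$ of each vertex choose the projection $\bar n$ of an integer vector with $H(n)=H(\alpha_{s_n})-H(\beta)$ for some $|s_n|<\Delta$. Choose a continuous function $s:\R^2\to(-\Delta,\Delta)$ equal to $s_n$ within $\epsilon/4$ of $\bar n$. The map
$$G(a,b)=\bar\alpha_{s(\bar\alpha(a)-\bar\beta(b))}(a)-\bar\beta(b)$$
omits all the points $\bar n$. The complement of these points has an open cover of multiplicity two by sets of diameter at most $3\epsilon$. Pull it back by $G$ and pass to connected components. By Lebesgue's covering theorem \cite{HW41}, in an open cover of a square of multiplicity two, some member meets two opposite sides. On this connected member $\bar\alpha(a)-\bar\beta(b)$ is constant up to $o(1)$, and one of $a,b$ takes all values. This proves the claim.

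\emph{Step 3: contradiction.} Two nested convex sets of bounded diameter and almost equal perimeters are close to each other. Take an admissible arc $\alpha$ whose convex hull has almost maximal perimeter. By Steps 1 and 2, its width is at least $10C_1+3$ in every direction if $\gamma_0$ is large. Let $\alpha_0$ be its shortest initial part of minimal width $10C_1$. There is a unit covector $\eta$ whose maximum on $\alpha$ exceeds its maximum on $\alpha_0$ by at least $1$.

Put $k=\lceil 3A\rceil$. For $1\le i\le k$, let $u_i$ be the first moment at which $\eta$ exceeds its maximum on $\alpha_0$ by $i/k$. Let $\alpha_i=\alpha[u_i',u_i]$ be the shortest subarc ending at $u_i$ whose hull has the same perimeter as that of $\alpha_0$. By Step 2, all these hulls are translates of each other up to $o(1)$. The translation $y$ from $\alpha_i$ to $\alpha_{i+1}$ satisfies $\eta(y)=1/k+o(1)$.

The sequences $u_i$ and $u_i'$ are non-decreasing. Hence for some $i$ the arcs $\alpha_i$ and $\alpha_{i+1}$ differ only by two parts of diameter at most $C_1$. These two parts lie in a strip of width $2C_1$, whereas $\alpha_i$ has width at least $9C_1$ in every direction. So the two hulls have the same support function on an interval of directions of length $c/A$. This forces $y=o(1)$, a contradiction.
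\end{proof}

\subsection{Rational directions and holes.}

\begin{lemma}\label{lem:hole}
If $t$ is large and a cell $Q$ of time $t$ contains a point where $V_t\le V_*$ and $v_t\le v_*$, then $Q$ contains a cell of time $t+C(D)$ disjoint from $E$.
\end{lemma}
\begin{proof}
In this proof constants may depend on $D$. We work at the centre of the inner ball of $Q$. The surface $M$ bounds a domain $\Omega\subset\T^3$. Give a saddle $z_j$ the sign $\epsilon_j=\pm1$ according to whether $\Omega$ lies below or above it.

The dual lattice has a basis $q_1,q_2,q_3$ with $\|q_a\|^*_t\le C$, such that for $i\ne j$ one of the numbers $q_a(z_j-z_i)$ is at distance at least $c$ from $\Z$. This follows from the bounds on $V_t$ and $v_t$, by taking a reduced basis. Put
$$S(q)=\sum_{\text{saddles}}\epsilon_je^{2\pi i\,q(z_j)}.$$
Let $z_1$ be a saddle. For any integer covector $q_0$, the mean of $S(q)e^{-2\pi i\,q(z_1)}$ over $q=q_0+\sum k_aq_a$, $0\le k_a<R$, equals $\epsilon_1$ up to $C/R$. Fix $R$ so that $|S(q)|\ge3/4$ for one of these $q$. Choose $q_0$ at bounded $\|\cdot\|_t^*$-distance from $R'e^tH$, where $R'$ is a constant much larger than $R$. Then $q(\ee)$ is comparable to $e^t$, and the parameter $h_q$ of $q/q(\ee)$ lies in the half of the inner ball of $Q$. Moving the saddles to their positions at $h_q$ changes $q(z_j)$ by $o(1)$, because these positions are critical for $q$.

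Let $\chi(s)$, $s\in\R/\Z$, be the Euler characteristic of $\Omega\cap\{q=s\}$. Up to a common sign, this step function jumps by $\epsilon_j$ at $q(z_j)$. So the first Fourier coefficient of its derivative has modulus at least $1/2$. If $\chi$ vanished on all intervals of length at least $c$ between critical values, it would be bounded by $2g$ and supported on a set of measure at most $2gc$. For small $c$ this is impossible.

So $\chi\ne0$ on an interval of regular values of length $c$. A subsurface of a union of $2$-tori with non-zero Euler characteristic has a contractible boundary curve. Hence $h_q$ has a cylinder of null-homotopic closed leaves of height $c\delta_t$. Cutting it along the leaves through the endpoints of $\sigma$, we get a tower of width $c\delta_t$ with vector $0$. By \eqref{eq:hull}, its middle orbit remains periodic for $|h-h_q|_t\le c\delta_t$. Such $h$ are not in $E$.
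\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:spread}]
Take $h\in E$ satisfying Lemma \ref{lem:drift}, and a large $n$ for which the sum of $\gamma_-$ exceeds $\theta Dn$. If $D$ is large, at least $\theta n/4$ windows have $V_t\le V_*$ and $\gamma_-\ge\gamma_0$. By Lemmas \ref{lem:volume} and \ref{lem:hole}, each of the corresponding cells $Q_t(h)$ has a hole of relative area $c(D)$. Let $D'$ be a multiple of $D$ larger than the delay $C(D)$ of Lemma \ref{lem:hole}. At least $c(D)\theta n$ of these times $t$ lie in one residue class modulo $D'$, and along one class the losses of area multiply. So these points $h$ are covered by cells of time $Dn+O(1)$ of total area at most $C_Me^{-c(D)\theta n}$, for large $n$. Apply Lemma \ref{lem:dim}.
\end{proof}

\section{Leaves that move ballistically.}\label{sec:ballistic}
\subsection{Ballistic times.}

\begin{definition}[\textbf{\emph{Ballistic times}}]
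Let $L$ be a large integer. A time $t$ is \emph{$L$-ballistic} if there is a covector $\eta$ with $|e^L\eta|\le2/t$ such that
$$\delta_t\le N(\eta)\le C\delta_t,\qquad e^{-L}N(e^L\eta)\le(1+1/L)\,e^LN(e^{-L}\eta).$$
\end{definition}

This says that \eqref{eq:scale} is almost an equality: nearly all small crossings line up to form large ones. By \eqref{eq:scale}, such a covector satisfies
\begin{equation}\label{eq:back}
N(e^k\eta)\le Ce^k\delta_t\quad\text{and}\quad|\eta|_{t-k}\le Ce^{-k}\qquad(0\le k\le L).
\end{equation}

\begin{lemma}\label{lem:ballistic}
Let $\theta>0$ and let $L$ be large in terms of $\theta$ and $g$. For $h\in E$ outside a negligible set, the times that are not $L$-ballistic have upper density at most $\theta$.
\end{lemma}
\begin{proof}
First, $v_t\ge-C_M$ on $E$. Indeed, a function of integral $C\delta_t$ hits the crossings of two coordinate covectors for $|\cdot|_t$. So some segment of length $e^t/C_M$ contains no such crossing. The vectors of its initial parts are distinct, have bounded height, and project into a $|\cdot|_t$-ball of radius $C$. This ball therefore has area at least $e^t/C_M$.

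Put $\Gamma=D-\gamma_++C\ge1$ for each window. By \eqref{eq:volume} and Proposition \ref{prop:spread}, we can make the upper mean of $\Gamma/D$ as small as we wish by taking $D$ large. So it suffices to show that a late window $[t,t+D]$ contains at most $C(L^2\Gamma+Le^{-2L}D)$ times that are not $L$-ballistic. We may assume $\gamma_+\ge 3L$.

Take $\eta$ realizing $\gamma_+$, with $|\eta|_t=1/2$. For $0\le i\le i_1=\lfloor\gamma_+\rfloor-1$ put $\varphi(i)=-\log(e^iN(e^{-i}\eta))$. We have $\varphi(0)\ge t-C$, and $\varphi(i_1)\le t+D-i_1$ because $|e^{-i_1}\eta|_{t+D}>1$. By \eqref{eq:scale}, $\varphi$ never decreases by more than $\log3$, so its values lie in $[t-C,t+\Gamma+C]$. By \eqref{eq:scale} again, $\varphi(i+L)-\varphi(i-L)\ge-2e^{-2L}$. The sum of these differences over $L\le i\le i_1-L$ is at most $CL\Gamma$. Hence all indices, with at most $C(L^2\Gamma+Le^{-2L}D)$ exceptions, lie in this range and satisfy
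$$\varphi(i+L)-\varphi(i-L)\le\log(1+1/L).$$
For such $i$ we have $\varphi(i+1)\le\varphi(i)+C$. So every time $s$ with $N(e^{-i-1}\eta)<\delta_s\le N(e^{-i}\eta)$ is $L$-ballistic, with covector $e^{-i}\eta$. A run of $k$ consecutive such indices gives at least $k-C$ such times, all in $[t-C,t+D+C]$. Different runs give different times, and the bound follows.
\end{proof}

\begin{lemma}[U-turns are thin]\label{lem:uturn}
Let $L$ be large in terms of $m\ge1$, and let $t$ be a large $L$-ballistic time with covector $\eta$. If along a tower $\eta$ first rises by $1/(2m)$ and later falls by $1/(2m)$, then the width of the tower is at most $Cm\delta_t/L$.
\end{lemma}
\begin{proof}
Put $\eta_0=e^L\eta$ and $R=e^L/(2m)$. One step changes $\eta_0$ by $o(1)$. Around a maximum we find a subtower $Y$, of the same width $\lambda$, along which $\eta_0$ rises by $R+o(1)$ and comes back, with oscillation at most $R+1$. Take $\psi$ hitting the $\eta_0$-crossings, with $\int\psi\le(1+1/L)N(\eta_0)$. As $Y$ contains at least $R$ disjoint crossings, $\int_Y\psi\ge R\lambda$. Let $\psi'$ be equal to $\psi$ outside $Y$, to $3$ on the base of $Y$, and to $0$ on its other floors.

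Consider an $(e^{-L}\eta)$-crossing that passes completely through $Y$ exactly $k$ times. Its at most $k+1$ parts outside $Y$ change $\eta_0$ by at least $e^{2L}-2R-2-k$ in total. So the sum of $\psi'$ along it is at least
$$(1-o(1))(e^{2L}-2R-2)-k-(k+1)+3k\ge(1-1/L)e^{2L}.$$
Thus $(1-1/L)e^{2L}N(e^{-L}\eta)\le(1+1/L)N(\eta_0)-(R-3)\lambda$. Since $t$ is ballistic, this gives $(R-3)\lambda\le3N(\eta_0)/L\le Ce^L\delta_t/L$.
\end{proof}

\subsection{Tubes.}

Ballistic motion can come from orbits that repeat one word many times. We show that this is rare. The following observation is proved by moving two nearby points forwards and backwards together:
\begin{itemize}
\item[(P)] \emph{if a segment avoids $J(\Delta)$ and $|y_{i+p}-y_i|<\Delta$ for one index $i$, then its whole itinerary has period $p$.}
\end{itemize}
A word is \emph{primitive} if it is not a power of a shorter word. If $w$ is primitive, then $ww$ has no period shorter than $w$ \cite{FW65}.

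\begin{definition}[\textbf{\emph{Tubes and tube times}}]
Let $h\in E$. A vector $x\in\Z^3$ is a \emph{tube at time $s$} if $|H(x)|\le\delta_s/4$ and some segment avoiding $J(\delta_s)$ has itinerary $ww$, where $w$ is a primitive word with vector $x$. Put
$$d=-\log|H(x)|,\qquad j=\log\frac{\delta_s|\bar x|_s}{|H(x)|},$$
and call $j$ the \emph{depth}. If $j\ge j_0$, the times in $[d-2j,d]$ are called \emph{$j_0$-tube times}.
\end{definition}

\begin{lemma}\label{lem:tube}
Let $\theta>0$ and let $j_0$ be large in terms of $\theta$ and $g$. For $h\in E$ outside a negligible set, the $j_0$-tube times have upper density at most $\theta$.
\end{lemma}
\begin{proof}
By (P), the points of one period of a tube are $\delta_s$-separated. So they belong to a tower of width $\delta_s$, and \eqref{eq:hull} applies. In particular $|\bar x|_s\le C$ and $s+j\le d+C$. It also follows that for a suitable $C_0$, at every parameter of the cell $Q_{s+C_0}(h)$, the word $ww$ is followed by a segment avoiding $J(\delta_s/2)$, and $|H(x)|<\delta_s/2$.

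Fix one parameter of $E$ in this cell. The segment lies in a branch of the return map to $J(\delta_s/2)$. By (P), $x$ is the vector of the least period of the part of that branch outside $J(\delta_s/2)$. Hence at most $C$ vectors are tubes at time $s$ for some parameter of the cell. Attach them to the cell and apply Lemma \ref{lem:res} with a small $\theta'$.

For each $x$ choose the time $s$ that maximizes its depth $j$, and suppose $j\ge j_0$. Then $x$ gives a resonant interval of length at least $j-C$ inside $[s,d-2]$. The vector $x$ is a tube at all times of $[s,d-2]$, so these intervals overlap at most $C$ times. Let $n$ be large and consider the $x$ with $d-2j\le n$. Lemma \ref{lem:res} gives $j-C\le\theta'(n+2j)$, so their intervals lie in $[0,2n]$. Therefore the sum of their depths is at most $C\theta'n$.
\end{proof}

\subsection{Near saddle connections.}

Call a time \emph{regular} if it is $L$-ballistic and is not a $(\frac12\log m)$-tube time. For a covector $\eta$ write $[x,y]=\eta(x)H(y)-\eta(y)H(x)$.

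\begin{proposition}\label{prop:regular}
Let $m$ and $k_0$ be large, and let $L$ be large in terms of them. Let $h\in E$, let $t$ be a large regular time with covector $\eta$, and put $\delta=\delta_t$. Then the return map to some interval of length at most $\delta$ has the following properties.
\begin{itemize}
\item[1.] It has two branches of width at least $\delta/m^5$ whose vectors satisfy $|[x_1,x_2]|\ge\delta/m^6$.
\item[2.] There are $k\in[k_0,C(k_0)]$ and points $b,b'\in\widehat M$ such that $r=b'-b$ satisfies
$$0<H(r)\le Ce^{-k}\delta .$$
These points are both lifts of marked points, or both lifts of one point, so $r\in\RR$. Each of them lies within $o(1)$ of the middle leaf of a branch of width at least $\delta/k$, and within $\delta$ of its height.
\end{itemize}
\end{proposition}
\begin{proof}
\emph{Step 1: a tower of width $c\delta$ along which $\eta$ changes by $1/m$.} Take $\Delta=c\delta$ such that $J(\Delta)$ has measure at most $\delta/2$. Suppose that the part outside $J(\Delta)$ of a branch of the return map to $J(\Delta)$ contains $X$ disjoint $\eta$-crossings and no more. Then $X$ of its floors hit all these crossings. Since $N(\eta)\ge\delta$, some branch has width $\lambda$ with $\lambda X\ge c\delta$.

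Take an orbit in this part, and let $p\le\infty$ be minimal such that $|y_{i+p}-y_i|<\Delta$ for some $i$. Each subsegment of length at most $p$ belongs to a tower of width $\Delta$. Suppose that none of them changes $\eta$ by $1/m$ or more. Then by (P) the itinerary repeats a word of length $p$, which is primitive by minimality of $p$. Its vector $x$ satisfies $|\eta(x)|<1/m$ and $\lambda\le|H(x)|<\delta$. The number of periods is $\nu\ge X/(2|\eta(x)|)\ge m/2$.

The two middle periods avoid $J(\nu|H(x)|/3)$. So $x$ is a tube at a time $s$ with $\delta_s\ge c\delta/|\eta(x)|\ge cm\delta$. (Here $s\ge t_*$ for large $t$, because there are finitely many tubes at time $t_*$.) By \eqref{eq:back}, $|\eta|_s\le C/m$. Hence $\delta_s|\bar x|_s\ge cm\delta$, and the depth is at least $d-t+\log(cm)$, with $d>t$. So $t$ is a tube time, which is excluded.

We thus have a tower with base $B$ of length $\Delta$ along which $\eta$ rises by at least $1/m$, after changing the sign of $\eta$ if necessary.

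\emph{Step 2: choice of the interval.} Let $\mathcal S_k$ consist of $0$ and of the vectors of the towers of width at least $\delta/k$ that start in $B$ and arrive within $\delta$ of $B\cup J(\delta)$. The base of such a tower contains a point of a fixed net of $Ck$ points. The orbit of this point arrives at one of its first $Ck$ visits to the $2\delta$-neighbourhood of $B\cup J(\delta)$. So $\mathcal S_k$ has at most $Ck^2$ elements.

The sum of $k^4e^{-k}$ over $k\ge k_0$ is small. Hence we can choose $B'=(a,a')\subset B$, of length at least $\Delta/2$, such that for all integers $k\ge k_0$ and all $x,x'\in\mathcal S_k$
\begin{equation}\label{eq:generic}
|\beta'-\beta+H(x'-x)|>Ce^{-k}\delta .
\end{equation}
Here $\beta\in\{a,a'\}$, and $\beta'$ is either the other endpoint of $B'$ or an endpoint of an exchanged interval.

Every branch of the return map to $B'$ starts with a rise of $\eta$ by $1/m$. By Lemma \ref{lem:uturn}, the vector $x$ of a branch of width greater than $Cm\delta/L$ satisfies $\eta(x)\ge1/(2m)$. By \eqref{eq:drift}, the vectors of the branches, weighted by their widths, add up to zero. In particular some branch has width at most $Cm\delta/L$.

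\emph{Step 3: proof of 1.} Let $x_1$ be the vector of the widest branch. Suppose $|H(x_1)|\le\delta/m^4$. Then $x_1$ is a tube at time $t+C$, its word being primitive because the floors are disjoint. Its depth is at least $d-t-\log(Cm)\ge(d-t)/2\ge2\log m$, so $t$ is a tube time. Therefore $|H(x_1)|>\delta/m^4$. All heights of return vectors are at most $\delta$ in absolute value, so some branch of width at least $c\delta/m^4$ has a vector $x_2$ whose height has the opposite sign. Both $\eta(x_1)$ and $\eta(x_2)$ are at least $1/(2m)$, which gives 1.

\emph{Step 4: proof of 2.} There are at most $C$ branches. So for some integer $k\in[k_0,C(k_0)]$, each branch is either \emph{wide}, of width at least $\delta/k$, or \emph{thin}, of width at most $e^{-k}\delta$. For large $L$ both kinds occur. Let $(u,u')\subset B'$ be a maximal block of consecutive thin branches.

The point $u$ is an endpoint of $B'$ or of a wide branch. So $u=\beta+H(x)$, where $x\in\mathcal S_k$ and $\beta$ is an endpoint of $B'$ or of an exchanged interval. Likewise $u'=\beta'+H(x')$. Since $0<u'-u\le Ce^{-k}\delta$, condition \eqref{eq:generic} leaves two cases. Either $\beta$ and $\beta'$ are both endpoints of exchanged intervals, or they are the same endpoint of $B'$. Take for $b,b'$ the corresponding points on the leaves of $u$ and $u'$.
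\end{proof}

\section{A coordinate transversal to the leaves.}\label{sec:tau}

We want to apply Lemma \ref{lem:res} to the vectors $r$ of Proposition \ref{prop:regular}. A bound on $\|r\|_s$ leaves too many of them when $v_s$ is large. In this Section we build a finer coordinate, which counts the long strands of leaves lying between two points.

Fix $h$ and a large time $t$, and put $\delta=\delta_t$. Let $2\le\mu\le e^{ct}$, where $c$ is so small that every quantity $\mu^C\delta$ below is $o(1)$. Two heights are \emph{close} if they differ by at most $\mu^C\delta$.

\begin{definition}[\textbf{\emph{Arcs and frames}}]
A \emph{$\mu$-arc} is a lift of the middle leaf of a tower of width at least $\delta/\mu$, for some parameter of the cell $Q_t(h)$. A \emph{$\mu$-frame} is a pair of branches of width at least $\delta/\mu$, with independent vectors $x_1,x_2$, of the return map to an interval of length at most $\delta$, for some parameter of $Q_t(h)$.
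\end{definition}

By \eqref{eq:hull}, all heights on a $\mu$-arc are close. Given a frame, pick a point $a\in\sigma$ in its interval. Complete the two $\mu$-arcs by short straight segments to paths $P_1,P_2$ from $a$ to $a+x_1$ and $a+x_2$.

\subsection{Counting intersections.}

Choose $\rho>0$, depending on $M$, so small that inside any ball of radius $100\rho$ the leaves of any one height have total length at most $C\rho$ and total curvature at most $C$. This is possible, uniformly on $U$, because the saddles are non-degenerate. Cut all arcs into \emph{pieces} of length between $\rho/2$ and $\rho$. We have the following estimate.
\begin{itemize}
\item[(V)] \emph{Given a $\mu$-arc and a point $b\in\R^3$, at most $\mu^C$ integer translates of its pieces pass within $10\rho$ of $b$ at a height close to that of $b$.}
\end{itemize}
Indeed, the tower is embedded in $M$. So these pieces lie in disjoint ribbons on $\widehat M$, of length at least $c\rho$ and height at least $\delta/\mu$. By the choice of $\rho$, the products of length and height of these ribbons add up to at most $\rho\mu^C\delta$.

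\begin{lemma}\label{lem:cross}
Identify a plane $\Pi=\{H=s\}$ with $\R^2$. Let $Z$ be a $1$-cycle that is a signed sum of projections of distinct integer translates of $P_1,P_2$, all at heights close to $s$. Let $f$ be a function on $\Pi$ that is locally constant off $Z$ and whose jumps are given by $Z$. Then $f$ varies by at most $\mu^C$ on any disc of radius $\rho$, and also along the projection of any $\mu$-arc at a height close to $s$.
\end{lemma}
\begin{proof}
A closed curve of total curvature $C$ has winding numbers at most $C$. Closing a piece by its chord, we see that its algebraic intersection with a straight segment is at most $C$. So (V) gives the first claim.

To \emph{realize} an arc in $\Pi$, slide it to the height $s$ along the gradient lines of $H|_{\widehat M}$. Make an exception for its end pieces and for the pieces that come within $\rho$ of a saddle at a height close to $s$, and replace those by straight \emph{bridges}. The remaining pieces move by $o(1)$ and become arcs of $\Pi\cap\widehat M$.

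Realizing all the paths of $Z$, with their endpoints kept, adds to $f$ the winding numbers of small loops, one for each piece. By (V), $f$ changes by at most $\mu^C$ at each point. Realize also the given $\mu$-arc, and push it slightly off $\widehat M$ inside $\Pi$. It now meets the realized cycle only where one of the two runs on a bridge. The bridges lie near translates, at heights close to $s$, of at most $C$ points. By (V) this concerns at most $\mu^C$ pieces of the arc, and the first claim applies to each of them.
\end{proof}

\subsection{Construction of the coordinate.}

Take a $\mu$-frame and put $\ell=\det(x_1,x_2,\cdot\,)$. By the choice of $\ee$ we have $\ell(\ee)\neq0$, and we order $x_1,x_2$ so that $\ell(\ee)>0$. Orient $\R^2$ by $\bar x_1,\bar x_2$. Let $\omega$ be the winding number function of the projection $\Lambda$ of the closed path
$$P_1+(P_2+x_1)-(P_1+x_2)-P_2 .$$
The sum of its translates by $\Z\bar x_1+\Z\bar x_2$ is the degree of a map of tori, and equals $1$. For $b\in\R^3$ define
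\begin{equation}\label{eq:tau}
\tau(b)=\sum_{n\in\Z^3}\omega(\bar b-\bar n)\big(\mathbf 1[H(a+n)<H(b)]-\mathbf 1[\ell(n)<0]\big).
\end{equation}
The sum is finite: $\bar n$ is bounded, and $H$ and $\ell$ are both positive on $\ee$. Over the projections of the paths we extend $\tau$ equivariantly by nearby values.

\begin{proposition}\label{prop:tau}
The function $\tau$ has the following properties.
\begin{itemize}
\item[1.] $\tau(b+n)=\tau(b)+\ell(n)$ for $n\in\Z^3$.
\item[2.] $\tau(b)$ changes by at most $\mu^C$ when $b$ moves by $\rho$ at constant height, or along $\ee$ to a close height, or along a $\mu$-arc. The same holds when $h$ is replaced in \eqref{eq:tau} by another parameter of $Q_t(h)$.
\item[3.] If $\ell$ is not proportional to $H$, then the index of $\Z x_1+\Z x_2$ in $\Z^3\cap\ker\ell$ is at most $\mu^C$.
\end{itemize}
\end{proposition}
\begin{proof}
Shifting the summation index, we see that $\tau(b+n)-\tau(b)$ is the signed number of cosets of $\Z x_1+\Z x_2$ on which $\ell$ lies between $-\ell(n)$ and $0$. This proves 1.

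On a plane $\Pi=\{H=s\}$, the jumps of $\tau$ form a cycle $Z_s$ as in Lemma \ref{lem:cross}. Indeed, the coefficient of $P_1+n$ is the difference of the brackets in \eqref{eq:tau} for $n$ and $n-x_2$. The terms with $\ell$ cancel, and the rest vanishes unless $H(a+n)$ is close to $s$. The same holds for $P_2$. So Lemma \ref{lem:cross} controls $\tau$ inside $\Pi$. Next we show that
\begin{equation}\label{eq:W}
\sum_{n:\ H(a+n)\text{ close to }H(b)}|\omega(\bar b-\bar n)|\le\mu^C .
\end{equation}
By Lemma \ref{lem:cross}, $\omega$ varies by at most $\mu^C$ on the $\rho$-neighbourhood of $\Lambda$. This neighbourhood meets every component of the complement of $\Lambda$, so $|\omega|\le\mu^C$. It remains to count the non-zero terms.

By (V), at most $\mu^C$ of the loops $\Lambda+\bar n$ pass within $5\rho$ of $\bar b$. Realize the others in the plane of $b$. They still wind around $b$. Fix one of them, of index $n_0$, and push it slightly off $\widehat M$. It meets another one only on a bridge of one of the two. The bridges come from at most $\mu^C$ pieces of $\Lambda$, so by (V) this happens for at most $\mu^C$ values of $n$. If two loops winding around $b$ are disjoint, the convex hull of one contains the other. Both are within $2\rho$ of translates of $\Lambda$, so $|\bar n-\bar n_0|\le4\rho$. Their heights are close, hence $n=n_0$. This proves \eqref{eq:W}.

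A move along $\ee$ changes only terms that appear in \eqref{eq:W}. So does a change of $h$ inside its cell, because $\omega(\bar b-\bar n)\ne0$ implies $|\bar b-\bar n-\bar a|_t\le C\mu$ by \eqref{eq:hull}. This proves 2.

The index in 3 is the number $d$ such that $\ell(\Z^3)=d\Z$. The function $\tau-\ell$ is periodic and bounded, so $\tau$ is unbounded on $\Pi$. Every value of $\tau$ on $\Pi$ is taken next to $Z_s$. By 1 and 2, it is therefore within $\mu^C$ of $\tau(a)+d\Z$. As $\tau$ moves by steps of at most $\mu^C$, we get $d\le\mu^C$.
\end{proof}

For $r=z_j-z_i+n\in\RR$ put $\tau[r]=\tau(z_j+n)-\tau(z_i)$. If $r$ is an integer vector, this is $\ell(r)$.

\begin{lemma}[Change of frame]\label{lem:change}
Let $\tau$ and $\tau'$ come from two $\mu$-frames, with vectors $x_1,x_2$ and $x_1',x_2'$. Let $|\eta|_t\le\mu$ and $|[x_1',x_2']|\ge\delta/\mu$. Then for all $r\in\RR$
$$|\tau[r]|\le\frac{|[x_1,x_2]|}{|[x_1',x_2']|}\,|\tau'[r]|+\mu^C(1+\|r\|_t).$$
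\end{lemma}
\begin{proof}
Let $w$ span $\ker\eta\cap\ker H$. Then $\det(x,y,w)$ is a fixed non-zero multiple of $[x,y]$. So $\ell'(w)\ne0$, and we can write $\ell=A\ell'+B\eta+B'H$ with $|A|=|[x_1,x_2]/[x_1',x_2']|\le\mu^C$. By Proposition \ref{prop:tau}, $|\ell(x_i')|\le\mu^C$. Evaluating on $x_1',x_2'$, we get $|B|\le\mu^C$ and $|B'|\le\mu^C/\delta$.

It suffices to show that the periodic function $F=\tau-A\tau'-B\eta-B'H$ has oscillation at most $\mu^C$. Next to the cycles $Z_s$ it is within $\mu^C$ of $F(a)$, by Proposition \ref{prop:tau} and \eqref{eq:hull}. Next to the cycles $Z'_s$ it is within $\mu^C$ of its value at the base point of the second frame. Start from any point and move in the direction $w$. The function $F$ is constant until we meet $Z_s\cup Z_s'$. This must happen, because $\tau'-\ell'$ is bounded and $\ell'(w)\ne0$. So all values of $F$ are within $\mu^C$ of two numbers. Any two points are joined by a chain of moves that change $F$ by at most $\mu^C$ each, so these two numbers differ by at most $\mu^C$.
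\end{proof}

\section{End of the proof.}\label{sec:end}

\begin{proof}[Proof of Proposition \ref{prop:local}]
We choose the parameters in the following order, all in terms of $g$. First comes a small $\theta$, then $m$ as required by Lemma \ref{lem:tube} and Proposition \ref{prop:regular}. Next come an integer $K$ much larger than $\log m$, and $k_0$ much larger than $K$. Last comes $L\ge K$ as required by Lemma \ref{lem:ballistic} and Proposition \ref{prop:regular}. The exponents $C$ below depend on none of these choices.

\emph{The candidates.} Let $Q$ be a cell of a large time $s$. If the conclusion 1 of Proposition \ref{prop:regular} holds at time $s$ for some $h_Q\in Q$ and some $\eta$ with $|\eta|_s\le C$, fix these data. They give an $m^5$-frame and a function $\tau_Q$. Let $\RR(Q,j)$ be the set of $r\in\RR$ such that, at the parameter $h_Q$,
\begin{equation}\label{eq:cand}
|\tau_Q[r]|\le e^{j/8},\qquad\|r\|_s\le e^{j/8}.
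\end{equation}
For the other cells let $\RR(Q,j)$ be empty.

For a given pair of marked points, \eqref{eq:cand} confines each of $\ell(n)$, $\eta(n)$ and $e^sH(n)$ to an interval of length $Ce^{j/8}$. By Proposition \ref{prop:tau}, each value of $\ell$ corresponds to at most $m^C$ cosets of $\Z x_1+\Z x_2$. The images of $x_1,x_2$ under $(\eta,e^sH)$ have size at most $m^C$ and determinant at least $m^{-6}$. So each coset contributes at most $m^Ce^{j/4}$ vectors. Hence $\RR(Q,j)$ has at most $m^Ce^{3j/8}\le e^{j/2}$ elements for $j\ge k_0/2$. By Lemma \ref{lem:res}, outside a negligible set, the resonant intervals in $[0,n]$ cover a length at most $n/4$ for large $n$.

Suppose that some $h\in E$ lies outside this set and outside the negligible sets of Lemmas \ref{lem:ballistic} and \ref{lem:tube}. We derive a contradiction. The non-regular times have upper density at most $2\theta$. By the maximal inequality, there is a set of times $t$ of lower density at least $1/2$ such that
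\begin{equation}\label{eq:pliss}
\text{in every interval $[s,t]$, the proportion of non-regular times is at most $\sqrt\theta$.}
\end{equation}
In particular these times are regular. We show that for every large such $t$, the interval $[t,t+1]$ lies in a resonant interval that ends before $t+C(k_0)$.

\emph{Going back in time.} Take $r$ and $k$ from Proposition \ref{prop:regular} at time $t$. By \eqref{eq:hull}, $|\bar r|_t\le Ck$. Put $t_0=t$, and let $t_{i+1}$ be the last regular time not exceeding $t_i-K$. Write $t_i-t_{i+1}=K+g_i$. Stop at the first $s=t_\nu$ with $|\bar r|_s\ge1$.

As $t\to\infty$, the height $H(r)$ is non-zero and tends to zero, so $|\bar r|\to\infty$. Also $g_i\le3\theta t_i$ when $t_i$ is large. Hence the procedure does stop, $s\to\infty$, and Section \ref{sec:tau} applies at each step. By \eqref{eq:pliss},
\begin{equation}\label{eq:gaps}
\nu\le(t-s)/K,\qquad\sum_{i<\nu}g_i\le\sqrt\theta\,(t-s+1).
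\end{equation}

For $i<\nu$ let $\tau_i$ be given by the frame of Proposition \ref{prop:regular} at time $t_i$. Let $\tau_\nu$ be given by the frame fixed for $Q=Q_s(h)$, with the parameter $h$ in \eqref{eq:tau}. The points $b,b'$ that define $r$ lie next to two $k$-arcs issued from one interval of length at most $\delta_t$. So Proposition \ref{prop:tau} gives
$$|\tau_0[r]|\le(mk)^C .$$

Let $i<\nu$ and let $\eta$ be the ballistic covector at time $t_i$. The frames of $\tau_i$ and $\tau_{i+1}$ are both $\mu$-frames at time $t_{i+1}$, with $\mu=m^6e^{K+g_i}$. We have $\|r\|_{t_i}\le1$, so $\|r\|_{t_{i+1}}\le\mu$. The bracket $[\cdot,\cdot]$ of the frame of $\tau_i$ has absolute value at least $\delta_{t_i}/m^6$. By \eqref{eq:hull} and \eqref{eq:back}, that of the frame of $\tau_{i+1}$ is at most
$$m^C|\eta|_{t_{i+1}}\delta_{t_{i+1}}\le m^Ce^{-K}e^{K+g_i}\delta_{t_i}.$$
The factor $e^K$ cancels, and this is where ballistic motion is used. Lemma \ref{lem:change} gives
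$$|\tau_{i+1}[r]|\le m^Ce^{g_i}\,|\tau_i[r]|+(me^{K+g_i})^C .$$

Put $j=t-s+k-C$, with an integer $C$ such that $H(r)\le e^{-s-j}$. Iterating the last inequality and using \eqref{eq:gaps}, we obtain
$$|\tau_\nu[r]|+\|r\|_s\le(\nu+1)\,(kme^K)^C\,m^{C\nu}e^{C\sum g_i}\le e^{j/10},$$
by the choice of $\theta$, $K$ and $k_0$. Passing from $h$ to $h_Q$ moves the marked points by $o(\delta_s)$. It changes $\tau_\nu[r]$ by at most $m^C$, by Proposition \ref{prop:tau}, and $\|r\|_s$ by a bounded factor, by Lemma \ref{lem:trans}. Thus $r\in\RR(Q,j)$. Since $|\bar r|_s\ge1$, the interval $[s,s+j]$ is resonant. It contains $[t,t+1]$ and ends before $t+C(k_0)$.

So the resonant intervals in $[0,n]$ cover more than $n/4$ for large $n$. This contradiction shows that $E$ is contained in a finite union of negligible sets.
\end{proof}

\section{Perspectives and open questions.}\label{sec:open}
\subsection{The value of the dimension.}
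The gap $\varepsilon(g)$ given by the proof is extremely small, and we prove no lower bound on the dimension.

\begin{problem}
Can $\varepsilon(g)$ be chosen independent of $g$? What is the dimension of the set of chaotic directions of the surface \eqref{eq:cos}?
\end{problem}

\subsection{Surfaces that depend on the direction.}
Theorem \ref{thm:main} concerns one surface at a time. It does not bound the union of the chaotic sets of all levels of a function, and it does not give Novikov's finer bound $1$ for generic surfaces \cite{N00}. Nor does it apply directly to the helicoids of tiling billiards \cite{P21}, which vary with the tile. When the surface moves with $H$, two distinct saddles can have the same height on an open set of directions. Lemmas \ref{lem:trans} and \ref{lem:hole} both use that this cannot happen on a fixed surface.

\begin{problem}
Extend Theorem \ref{thm:main} to every smooth family of surfaces $M_H$.
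\end{problem}

\end{document}
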